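\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Water waves without gravity]{On the water wave equations in the absence of gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the initial value problem for the irrotational water wave equations on $\R^n$, with neither gravity nor surface tension, is locally well-posed for large Sobolev data. This holds in every dimension, in finite or infinite depth, and the time of existence is uniform for values of gravity $0\le g\le1$. When $g=0$ the Taylor coefficient $a$ vanishes at infinity. We replace the usual lower bound on $a$ by the pointwise inequality $|D_ta|\le Ca$, which we derive from potential theory. We also show that for $g=0$ the free surface generically loses half a derivative with respect to the classical theory.
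\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the initial value problem (IVP) for the water wave equations without surface tension, written as in \cite{Za}, \cite{CSu},
\begin{equation}\label{ww}
\begin{cases}
\p_t\eta=G(\eta)\psi,\qquad x\in\R^n,\quad t\ge0,\quad 0\le g\le 1,\\[2pt]
\p_t\psi+g\eta+\dfrac12|\nabla\psi|^2-\dfrac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)}=0,\\[6pt]
(\eta,\psi)|_{t=0}=(\eta_0,\psi_0).
\end{cases}
\end{equation}
The fluid occupies $\Omega=\{(x,y):-b<y<\eta(x)\}$, where $b=1$ (flat bottom) or $b=\infty$ (infinite depth). For a function $f$ on $\R^n$, let $\cH f$ be the harmonic function in $\Omega$ with square integrable gradient which equals $f$ on the surface and has zero normal derivative on the bottom. The operator $G(\eta)$ is defined by
\[
\phi=\cH\psi,\qquad u=\nabla\phi,\qquad (V,B)=u|_{y=\eta},\qquad G(\eta)\psi=B-V\cdot\nabla\eta .
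\]
Since $\nabla\psi=V+B\nabla\eta$, the equations in \eqref{ww} are equivalent to
\begin{equation}\label{ww2}
(\p_t+V\cdot\nabla)\eta=B,\qquad (\p_t+V\cdot\nabla)\psi=\tfrac12(|V|^2+B^2)-g\eta .
\end{equation}
The velocity $u$ solves the Euler equations with the pressure
\begin{equation}\label{press}
p=P+gh,\qquad P=\tfrac12\cH(|V|^2+B^2)-\tfrac12|u|^2,\qquad h=\cH\eta-y .
\end{equation}
The stability of the surface is governed by the Taylor coefficient $a=-\p_yp|_{y=\eta}$, through the condition
\begin{equation}\label{taylor}
\inf_{x}\,a(x)>0 .
\end{equation}

For $g>0$ the local theory is well developed. Small data were treated by Nalimov \cite{Na}. Wu \cite{Wu1}, \cite{Wu2} showed that \eqref{taylor} always holds in infinite depth, and obtained well-posedness for large data when $n=1,2$. Lannes \cite{La} dealt with finite depth, and Alazard, Burq and Zuily \cite{ABZ} reached the class $(\eta,\psi)\in H^{s+1/2}$, $(V,B)\in H^s$, $s>1+n/2$. For flows with vorticity see \cite{CL}, \cite{Li}, \cite{CSh}, \cite{IPTT}. All these works rely on \eqref{taylor}, and their time of existence depends on the size of the infimum. Ebin \cite{Eb} gave an example of ill-posedness in which $a$ has the wrong sign. For planar fluids, $a$ has been allowed to vanish at corners of the surface in \cite{KW}, \cite{Wu3}, \cite{CEG}.

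The case $g=0$ describes motion driven by inertia alone (see for instance \cite{KSZ}), and it is the formal limit of \eqref{ww} for large velocities. Here \eqref{taylor} fails for \emph{every} Sobolev datum, because $a(x)\to g$ as $|x|\to\infty$. The closest earlier work is due to Agrawal \cite{Ag}. For $n=1$ and $b=\infty$ he obtained a time of existence which is uniform as $g\to0$, and a solution for $g=0$, in a class that includes corners and cusps. He left uniqueness for $g=0$ open. His proof uses conformal coordinates, in which $a$ is given by an explicit integral. For $n\ge2$, which contains the physical case, and for finite depth in any dimension, we know of no existence result in Sobolev spaces when $g=0$.

Here we settle existence, uniqueness and the limit $g\to0$ in all these cases. Let us explain the approach. The natural energy contains the term $\int a\,|\p^\alpha\eta|^2$. As in \cite{KW} and \cite{Ag}, one can do without \eqref{taylor} provided that $D_ta/a$ is bounded, where $D_t=\p_t+u\cdot\nabla$. We have no explicit formula for $a$, so we compare $D_tP$ with $P$ inside the fluid. When $g=0$,
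\[
-\Delta P=|\nabla u|^2,\qquad |\Delta D_tP|\le C\big(|\nabla u|^2+|\nabla^2P|^2\big).
\]
The main new estimate is that the Green potential of $|\nabla^2P|^2$ is bounded pointwise by a multiple of $P$ (Lemma \ref{key}). It remains to find an energy estimate which never uses the unweighted $L^2$ norm of $\p^\alpha\eta$. For this we employ Alinhac's good unknown \cite{Al} in Lagrangian coordinates, in the manner of Gu and Wang \cite{GW}.

For integers $k\ge k_0:=n+4$, and $\inf(b+\eta)>0$, we set
\begin{align*}
K_k(\eta,\psi)&=\|(\eta,\psi,V,B)\|_{H^{k-1/2}}+\|(1+\eta/b)^{-1}\|_{L^\infty},\\
E_k(\eta,\psi)&=K_k(\eta,\psi)+\sum_{|\alpha|=k}\|\sqrt a\,\p^\alpha\eta\|_{L^2},
\end{align*}
with $1/\infty=0$. We shall see that $a\ge0$ and that $\sqrt a$ is bounded and Lipschitz, so $\sqrt a\,\p^\alpha\eta$ is a well defined distribution. A \emph{solution of class $k$} on $[0,T]$ is a solution $(\eta,\psi)\in C([0,T]:L^2\times L^2)$ of \eqref{ww} with $\sup_{[0,T]}K_k<\infty$.

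\begin{theorem}\label{main}
Let $n\ge1$ and $b\in\{1,\infty\}$. For each $M>0$ there is $T=T(n,M)>0$ with the following property. Let $g\in[0,1]$ and $k\ge k_0$, and assume
\begin{equation}\label{data}
E_{k_0}(\eta_0,\psi_0)\le M,\qquad E_k(\eta_0,\psi_0)\le M_k<\infty .
\end{equation}
Then \eqref{ww} has a solution of class $k$ on $[0,T]$, and it is the only solution of class $k_0$. It satisfies
\begin{equation}\label{main1}
\sup_{[0,T]}E_k(\eta,\psi)\le C(n,k,M,M_k)
\end{equation}
and
\begin{equation}\label{main2}
|(\p_t+V\cdot\nabla)a|\le C(n,M)\,a\qquad\text{on }[0,T]\times\R^n .
\end{equation}
If $(\tilde\eta,\tilde\psi)$ is another such solution, with gravity $\tilde g\in[0,1]$, then
\begin{equation}\label{main3}
\sup_{[0,T]}\|(\eta-\tilde\eta,\psi-\tilde\psi)\|_{L^2}\le C(n,M)\big(\|(\eta_0-\tilde\eta_0,\psi_0-\tilde\psi_0)\|_{H^{3/2}}+|g-\tilde g|\big).
\end{equation}
\end{theorem}

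\begin{remark}
(a) Every pair $\eta_0,\psi_0\in H^{k+1/2}$ with $\inf(b+\eta_0)>0$ satisfies \eqref{data} uniformly in $g\in[0,1]$. By interpolation, the solution is H\"older continuous in the data and in $g$, with values in $C([0,T]:H^r\times H^r)$, for each $r<k-1/2$. In particular \eqref{ww} is well-posed in $H^\infty$ in the sense of Hadamard. We do not discuss continuity at $r=k-1/2$, and we have not optimized $k_0$.

(b) If $(\eta,\psi)$ is a solution with gravity $g$, then $(\eta(\lambda t),\lambda\psi(\lambda t))$ is a solution with gravity $\lambda^2g$. So for $g=1$, data as in (a) and $\lambda\ge1$, the solution starting from $(\eta_0,\lambda\psi_0)$ exists up to time $T/\lambda$. After rescaling, it is within $O(\lambda^{-2})$ of the solution without gravity.

(c) By \eqref{main2}, $a$ stays comparable to its initial value along particle paths. Propagating a lower bound that decays at infinity is a device used by Cazenave and Naumkin \cite{CN} for Schr\"odinger equations with non-smooth nonlinearity. There the lower bound is a hypothesis on the data. Here no such hypothesis is needed.
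\end{remark}

For $g>0$ one has $a\ge cg$, and $E_k<\infty$ describes exactly the class of \cite{ABZ} with $s=k-1/2$. In that class $\eta\in H^k$. Our second result shows that for $g=0$ this class is not preserved, so the weight in $E_k$ cannot be removed.

\begin{theorem}\label{loss}
Let $g=0$, $k\ge k_0$ and $\eta_0=0$. Let $\mathcal B$ be the closed unit ball of $H^{k+1/2}(\R^n)$, and let $T$ be the common time of existence given by Theorem \ref{main} for $\psi_0\in\mathcal B$. For $\psi_0$ in a dense $G_\delta$ subset of $\mathcal B$,
\[
\eta(t)\notin H^r(\R^n)\qquad\text{for all } r>k-\tfrac12\text{ and all } t\in(0,T].
\]
\end{theorem}

Section 2 contains the estimates at a fixed time. Theorem \ref{main} is proved in Section 3 and Theorem \ref{loss} in Section 4.

\subsection{Notation}
We write $d=n+1$, so that $k_0=d+3$. Points of $\R^d$ are $z=(x,y)$ and vectors are $u=(u',u_d)$. The index $j$ and the multi-index $\alpha$ are horizontal. The reference domain is $D=\R^n\times(-b,0)$, with top $\Sigma=\{y=0\}$, and $\|\cdot\|_m$ is the norm of $H^m(D)$. Conditions on the bottom are void when $b=\infty$.

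We denote by $\cW$ the space of functions on $D$ with gradient in $L^2$ and zero trace on $\Sigma$. By the inequalities of Hardy and Poincar\'e, its compactly supported elements are dense.

A \emph{chart of size $K$} is a diffeomorphism $X:\overline D\to\overline\Omega$ which sends $\Sigma$ to the surface and the bottom to itself, with $\|X-\id\|_{k_0}\le K$ and $J:=\det\nabla X\ge1/K$. We put
\[
\nabla^X=(\nabla X)^{-T}\nabla,\qquad \dv^X=\nabla^X\cdot\,,\qquad A=J(\nabla X)^{-1}(\nabla X)^{-T}.
\]
Finally, $\Lambda_\e$ is a standard mollifier in $x$, with nonnegative kernel supported in $|x|\le\e$. Constants may always depend on $n$ and $k$, and never on $g\in[0,1]$.

\section{Preliminary estimates}

Solutions with positive gravity are provided by the following case of \cite[Theorem 1.2]{ABZ}.

\begin{lemma}[\cite{ABZ}]\label{abz}
Let $g>0$ and $s>1+n/2$. Assume that $\eta_0,\psi_0\in H^{s+1/2}$, $V_0,B_0\in H^s$, $\inf(b+\eta_0)>0$ and $\inf a_0>0$. Then for some $T>0$ the IVP \eqref{ww} has a solution with $\eta,\psi\in C([0,T]:H^{s+1/2})$, $V,B\in C([0,T]:H^s)$ and $\inf_{t,x}(b+\eta)>0$.
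\end{lemma}

We use freely the Moser estimates for products and compositions, as well as Friedrichs' lemma: if $f$ is bounded and Lipschitz and $w\in L^2$, then
\begin{equation}\label{fried}
\|[\Lambda_\e,f]\p_jw\|_{L^2}\le C\|\nabla f\|_{L^\infty}\|w\|_{L^2},\qquad \lim_{\e\to0}\|[\Lambda_\e,f]\p_jw\|_{L^2}=0 .
\end{equation}

Given a chart $X$ and a vector field $F\in L^2(D)$, define $\cS_XF\in\cW$ by
\[
\int_DA\nabla\cS_XF\cdot\nabla\varphi=\int_DF\cdot\nabla\varphi\qquad\text{for all }\varphi\in\cW .
\]
Then $\cH_Xf:=f-\cS_X(A\nabla f)$ is the harmonic extension of $f|_\Sigma$, read in the chart $X$. Testing with truncations shows that it lies between the infimum and the supremum of $f|_\Sigma$.

\begin{lemma}\label{ell}
Let $X,\tilde X$ be charts of size $K$, $0\le m\le k_0-1$ and $k\ge k_0$. With $C=C(K)$,
\begin{align}
\|\nabla\cS_XF\|_m&\le C\|F\|_m,\label{e1}\\
\|\nabla\cS_XF\|_{k-1}&\le C\big(\|F\|_{k-1}+\|X-\id\|_k\|F\|_{k_0-1}\big),\label{e2}\\
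\|\nabla(\cH_Xf-\cH_{\tilde X}\tilde f)\|_m&\le C\big(\|\nabla(f-\tilde f)\|_m+\|X-\tilde X\|_{m+1}\|\nabla\tilde f\|_{k_0-1}\big).\label{e3}
\end{align}
Suppose that $X(t)$ has size $K$ and that $X-\id$, $f\in C^1_tH^{d+1}(D)$. Then $\cH_Xf-f\in C^1_t\cW$, $\nabla\cH_Xf\in C^1_tH^d(D)$, and
\begin{equation}\label{e4}
\|\nabla\p_t\cH_Xf\|_d\le C\big(\|\p_tf\|_{d+1}+\|\p_tX\|_{d+1}\|f\|_{d+1}\big).
\end{equation}
\end{lemma}

\begin{proof}
The matrix $A$ is uniformly elliptic and $\|A-I\|_{k-1}\le C\|X-\id\|_k$. Thus \eqref{e1} and \eqref{e2} are the usual regularity estimates in a flat domain: one takes horizontal difference quotients, recovers the vertical derivatives from the equation, and bounds the commutators by Moser's estimates. The other assertions follow from \eqref{e1} and the identity
\[
\cH_X\tilde f-\cH_{\tilde X}\tilde f=\cS_X\big((\tilde A-A)\nabla\cH_{\tilde X}\tilde f\big),
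\]
because $H^{k_0-1}\cdot H^m\subset H^m$ and $H^d(D)$ is an algebra.
\end{proof}

For the rest of this section we fix $(\eta,\psi)$ with $K_{k_0}\le K$, and the constants $c,C>0$ depend on $K$. As in \cite{ABZ}, let
\[
\cL f=(1+y/b)\,e^{\kappa y\langle D_x\rangle}f,\qquad X_\eta(x,y)=(x,\,y+\cL\eta(x,y)).
\]
The Jacobian of $X_\eta$ is $1+\eta/b+O(\kappa K)$. We fix $\kappa=\kappa(K)>0$ small. Then $\|\cL f\|_m\le C\|f\|_{H^{m-1/2}}$, and $X_\eta$ is a chart of size $C$.

By Lemma \ref{ell}, $u\in H^{k-1}(\Omega)$ if $K_k<\infty$. Moreover $u'=\cH V$, $\p_ju_d=\p_yu_j$ and $\p_yu_d=-\dv u'$. A second application of the lemma gives
\begin{equation}\label{ubound}
\|u\|_{H^k(\Omega)}+\|\nabla P\|_{H^{k-1}(\Omega)}+\|\nabla(h+y)\|_{H^{k-1}(\Omega)}\le C(K_k).
\end{equation}
In particular $\eta$, $u$ and $P$ are bounded in $C^3$, and $a$ is bounded in $C^2$. For the bound on $P$ itself we use \eqref{press} and the maximum principle.

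If $b=\infty$, let $\Omega^*=\Omega$. If $b=1$, let $\Omega^*=\{-2-\eta<y<\eta\}$, and extend $\phi$, $P$ and $h$ evenly across $y=-1$. In both cases $\phi$ is harmonic in $\Omega^*$, $h$ is superharmonic, and
\[
-\Delta P=|S|^2\ \text{ in }\Omega^*,\qquad P=0\ \text{ on }\p\Omega^*,\qquad\text{where } S=\nabla u=\nabla^2\phi .
\]
The domain $\Omega^*$ satisfies interior and exterior ball conditions with radius $c$. Put
\[
\delta(z)=\min\{1,\operatorname{dist}(z,\p\Omega^*)\},\qquad \Omega^*(z,r)=\{z'\in\Omega^*:|z'-z|<r\}.
\]
Let $\cG(z,z')$ be the Dirichlet Green function of $\Omega^*$, and $\cG f\in[0,\infty]$ the Green potential of $f\ge0$. We need three classical facts.

\begin{itemize}
\item[(G1)] If $w\ge0$ and $-\Delta w\ge f\ge0$ in $\Omega^*$, then $\cG f\le w$.
\item[(G2)] If $\nabla w\in L^2(\Omega^*)$, $w=0$ on $\p\Omega^*$ and $\Delta w$ is bounded, then $|w|\le\cG|\Delta w|$. If also $\Delta w\le0$, then $w=\cG(-\Delta w)$.
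\item[(G3)] If $w\ge0$ is superharmonic in $\Omega^*$, and $w\ge1$ on a ball in $\Omega^*$ with center $z_0$ and radius $r$, then $w\ge c(K,r,R)\,\delta$ in $\Omega^*(z_0,R)$.
\end{itemize}

The first two follow by exhausting $\Omega^*$ with bounded smooth domains $\Omega_m$. For (G2), note that the projections of $w$ onto $H^1_0(\Omega_m)$ for the Dirichlet inner product converge to $w$. The third is obtained from a chain of balls and Hopf's barrier.

The next lemma is due to Wu \cite{Wu2} and Lannes \cite{La}. We include the proof to keep track of $g$.

\begin{lemma}\label{sign}
One has $P=\cG|S|^2\ge0$ and
\begin{equation}\label{alow}
a\ge|\p_yP|_{y=\eta}|+cg .
\end{equation}
Moreover $\|\sqrt a\|_{W^{1,\infty}}\le C$.
\end{lemma}

\begin{proof}
The first claim is (G2), and it gives $-\p_yP\ge0$ on the surface. Since $\cH\eta\ge\inf\eta$, we have $h\ge\inf\eta-y$ in $\Omega$. On $\{\inf\eta<y<\eta\}$ the function $h$ is bounded and harmonic, with nonnegative boundary values. Hence $h\ge0$ everywhere. Also $h\ge r$ on the ball with center $(x,\inf\eta-2r)$ and radius $r$, for any $x$ and a small $r=r(K)$. By (G3), $-\p_yh\ge c$ on the surface, which proves \eqref{alow}. Finally, every nonnegative $C^2$ function on $\R^n$ satisfies $|\nabla a|^2\le2\|\nabla^2a\|_{L^\infty}a$.
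\end{proof}

We now show that averaging a source at unit scale increases its potential by at most a constant factor.

\begin{lemma}\label{smear}
For $f\ge0$ let $\cM f(z)=\int_{\Omega^*(z,2)}\delta f$. Then $\cG\cM f\le C\,\cG f$.
\end{lemma}

\begin{proof}
For $z'\in\Omega^*$, let $w$ be the Green potential of the indicator function of $\Omega^*(z',2)$. By Fubini's theorem it suffices to prove
\begin{equation}\label{dom}
\delta(z')\,w(z)\le C\,\cG(z,z'),\qquad z\in\Omega^* .
\end{equation}
If $\operatorname{dist}(z',\p\Omega^*)>2$, this is the mean value inequality for the superharmonic function $\cG(z,\cdot)$.

Otherwise $y\ge-C$ on $\Omega^*(z',2)$. Applying (G1) to a multiple of $1-\exp(y-\|\eta\|_{L^\infty})$ we get $w\le C$. Since $|\Delta w|\le1$ and $w=0$ on $\p\Omega^*$, the barrier associated with an exterior ball improves this to $w\le C\delta$.

Next, choose a ball $\mathbb B$ of radius $c$, within distance $C$ of $z'$, whose concentric dilate by the factor $4$ lies in $\Omega^*$. Comparison with the Green function of the larger ball gives $\cG\ge c$ on $\mathbb B\times\mathbb B$. Using (G3) in each variable in turn, we find
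\[
\cG(z,z')\ge c\,\delta(z)\delta(z')\qquad\text{for }|z-z'|\le2 .
\]
Thus \eqref{dom} holds on the support of $\Delta w$. It extends to all of $\Omega^*$ by the maximum principle, applied to the potentials in $\Omega_m$ that increase to $w$.
\end{proof}

\begin{lemma}\label{key}
One has $\cG\big(|\nabla^2P|^2\big)\le CP$ in $\Omega^*$.
\end{lemma}

\begin{proof}
Let $\mu=\sup P\le C$. The function $2\mu P-P^2$ is nonnegative, and
\[
-\Delta(2\mu P-P^2)=2(\mu-P)|S|^2+2|\nabla P|^2\ge2|\nabla P|^2 .
\]
By (G1), $\cG|\nabla P|^2\le\mu P$. In view of Lemmas \ref{sign} and \ref{smear}, it is therefore enough to show that for each $z\in\Omega^*$
\begin{equation}\label{local}
|\nabla^2P(z)|^2\le CI,\qquad I:=\cM\big(|S|^2+|\nabla P|^2\big)(z).
\end{equation}
Note that $I\le C$.

We first estimate the source $|S|^2$. Each $z'\in\Omega^*(z,1)$ is the vertex of a truncated cone in $\Omega^*(z,2)$, with aperture $c$ and any height $r\le c$. This cone contains a ball of radius $cr$ on which $\delta\ge cr$. On the cone of height one we have
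\[
\|w\|_{C^1(\rm cone)}\le C\big(\|w\|_{L^2(\rm ball)}+\|\nabla^{d+2}w\|_{L^2(\rm cone)}\big).
\]
We rescale this inequality and use that $S$ is bounded in $H^{d+2}(\Omega^*)$. The result is
\[
|S(z')|+r|\nabla S(z')|\le Cr^{-d/2}\big(r^{-1/2}I^{1/2}+r^{d+2}\big).
\]
Choose $r^{d+5/2}=cI^{1/2}$, or let $r\to0$ if $I=0$. Then $|S|\le Cr^{d/2+2}$ and $|\nabla S|\le Cr^{d/2+1}$, so that
\begin{equation}\label{source}
\big\||S|^2\big\|_{C^1(\Omega^*(z,1))}\le Cr^{d+3}\le CI^{1/2}.
\end{equation}

Now let $z'\in\Omega^*(z,1)$, $\rho=\rho(z')=1-|z'-z|$ and $\omega=\Omega^*(z',\rho/2)$. We use the Schauder estimates on a ball of radius comparable to $\rho$. They are applied to $P$ when $z'$ is within $c\rho$ of the boundary, and to $P$ minus its mean otherwise. With Poincar\'e's inequality and \eqref{source} they give
\[
|\nabla P(z')|+\rho|\nabla^2P(z')|\le C\rho^{-d}\int_\omega|\nabla P|+CI^{1/2}.
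\]
For $0<\tau<1$, the part of $\omega$ where $\delta<\tau\rho$ has measure at most $C\tau\rho^d$. On the remaining part we apply the Cauchy--Schwarz inequality. Hence
\begin{equation}\label{absorb}
|\nabla P(z')|+\rho|\nabla^2P(z')|\le C\tau\sup_\omega|\nabla P|+C\tau^{-1/2}\rho^{-(d+1)/2}I^{1/2}.
\end{equation}
The quantity $\Theta=\sup_{\Omega^*(z,1)}\rho^{(d+1)/2}|\nabla P|$ is finite, and $\rho\ge\rho(z')/2$ on $\omega$. So \eqref{absorb} yields $\Theta\le C\tau\Theta+C\tau^{-1/2}I^{1/2}$. Fixing $\tau$ small we get $\Theta\le CI^{1/2}$. Then \eqref{absorb} with $z'=z$ is \eqref{local}.
\end{proof}

\section{Proof of the main result}

\subsection{Lagrangian coordinates}
Consider a solution of class $k\ge k_0$. By \eqref{ww2}, \eqref{e3} and interpolation, $\cL\eta$ and $\cL\psi$ belong to $C^1_tH^{d+1}(D)$. Lemma \ref{ell} then shows that $\nabla\p_t\phi\in L^2$, and so
\[
\p_t\phi=\cH(\p_t\psi-B\p_t\eta)=-\big(p+gy+\tfrac12|u|^2\big).
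\]
Therefore $D_tu=-\nabla p-ge_d$.

Let $X$ solve $\p_tX=u(t,X)$ with $X(0)=X_{\eta_0}$. By \eqref{ubound} and the standard estimates for the flow of an $H^k$ vector field, $X(t)$ is a chart of $\Omega(t)$ and $X-\id$ is bounded in $H^k(D)$. Its Jacobian $J$ does not depend on $t$. Put $v=u\circ X$ and $\pi=p\circ X$. Then
\begin{equation}\label{lag}
\begin{gathered}
\p_tX=v,\qquad \p_tv+\nabla^X\pi=-ge_d,\qquad \dv^Xv=0,\\
\pi+gX_d=\cH_X\big(g(X_d-y)+\tfrac12|v|^2\big)-\tfrac12|v|^2 .
\end{gathered}
\end{equation}
Unless otherwise stated, constants in estimates at time $t$ depend only on $K_{k_0}(t)$ and on the size of $X(t)$. With $\cN_k=\|X-\id\|_k+\|v\|_k$, Lemma \ref{ell} gives
\begin{equation}\label{pest}
\|\nabla(\pi+gX_d)\|_{k-1}+\|\p_tv\|_{k-1}\le C\cN_k .
\end{equation}
By \eqref{e3} and interpolation, $X-\id$ and $v$ belong to $C^1_tH^{d+1}(D)$.

We have $\nabla v=(S\circ X)\nabla X$, and a symmetric trace free matrix is determined by its restriction to a hyperplane. Hence
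\begin{equation}\label{normal}
\p_yv=\mathbf M(\nabla X)\,\nabla_xv ,
\end{equation}
where $\mathbf M$ is a smooth function on the invertible matrices.

The map $Y=X'|_\Sigma$ is the flow of $V$, and $X|_\Sigma=(Y,\eta\circ Y)$. On $\Sigma$ we set
\[
N=J(\nabla X)^{-T}e_d=(\det\nabla Y)\,(-\nabla\eta\circ Y,\,1),\qquad \fa=\frac{a\circ Y}{\det\nabla Y}.
\]
Then, on $\Sigma$,
\begin{equation}\label{bdry}
\nabla^X\pi=-\fa N,\qquad \p_tN_i=-N\cdot\nabla^X_iv,\qquad \p_t(\psi\circ Y)=\tfrac12|v|^2-gX_d .
\end{equation}

\subsection{The Taylor coefficient}

\begin{lemma}\label{dta}
One has $|(\p_t+V\cdot\nabla)a|\le Ca$, and consequently $|\p_t\fa|\le C\fa$.
\end{lemma}

\begin{proof}
We have $P\circ X=\frac12(\cH_X|v|^2-|v|^2)$ and $h\circ X=\cH_X(X_d-y)-X_d$. By \eqref{e4}, the functions $Q=D_tP$ and $D_th$ vanish on the surface, and their gradients are bounded by $C$ in $H^d\subset L^\infty$.

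Differentiating the Euler equations gives $D_tS=-S^2-\nabla^2p$. Since $\Delta u=0$, we also have $\Delta D_tP=D_t\Delta P+2S:\nabla^2P$. Thus
\[
\Delta Q=2\tr S^3+4S:\nabla^2P+2g\,S:\nabla^2h .
\]
On the bottom $D_t$ is tangential, $\p_yP=0$ and $\p_yu'=\nabla_xu_d=0$. Hence $\p_yQ=D_t\p_yP+\p_yu\cdot\nabla P=0$ there.

To remove the term with $g$, let $F=2S\nabla(h+y)$. Then $\dv F=2S:\nabla^2h$, and $F_d=0$ on the bottom. Define $Q_2$, with $Q_2\circ X\in\cW$, by
\[
\int_\Omega\nabla Q_2\cdot\nabla\varphi=\int_\Omega F\cdot\nabla\varphi\qquad\text{whenever }\varphi\circ X\in\cW .
\]
By \eqref{e1} and \eqref{ubound}, $|\nabla Q_2|\le C$. The function $Q_1=Q-gQ_2$ vanishes on the surface and has zero normal derivative on the bottom. Its even extension satisfies
\[
|\Delta Q_1|=|2\tr S^3+4S:\nabla^2P|\le C\big(|S|^2+|\nabla^2P|^2\big)\quad\text{in }\Omega^* .
\]
From (G2) and Lemmas \ref{sign} and \ref{key} we obtain $|Q_1|\le CP$. Both functions vanish on the surface, so $|\p_yQ_1|\le C|\p_yP|$ there.

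Finally, on the surface $\nabla p=a(\nabla\eta,-1)$ and
\[
(\p_t+V\cdot\nabla)a=-D_t\p_yp=-\p_yQ_1-g\,\p_y(Q_2+D_th)+\p_yu\cdot\nabla p .
\]
By \eqref{alow}, each term is bounded by $Ca$.
\end{proof}

\subsection{The linear estimate}
Let $\xi\in W^{2,\infty}_tH^1(D)$ be a vector field with $\xi_d=0$ on the bottom, and let $\sigma\in L^\infty_tH^1(D)$ vanish on $\Sigma$. Following \cite{Al} and \cite{GW}, define
\[
U=\p_t\xi-\xi\cdot\nabla^Xv,\qquad \Pi=\sigma-\xi\cdot\nabla^X\pi,\qquad e[\xi]=\int_DJ|U|^2+\int_\Sigma(\sqrt{\fa}\,N\cdot\xi)^2 .
\]
By \eqref{bdry}, on $\Sigma$ we have $\Pi=\fa\,N\cdot\xi$ and $N\cdot U=\p_t(N\cdot\xi)$. On the bottom $U_d=0$. An integration by parts therefore gives
\[
\frac{d}{dt}e[\xi]=2\int_DJ\,U\cdot(\p_tU+\nabla^X\Pi)+2\int_DJ\,\Pi\dv^XU+\int_\Sigma\p_t\fa\,(N\cdot\xi)^2 .
\]
By Lemma \ref{dta},
\begin{equation}\label{lin}
\frac{d}{dt}e[\xi]\le C\big(e[\xi]+\mathcal R^2\big),\qquad \mathcal R:=\|\p_tU+\nabla^X\Pi\|_0+\|\dv^XU\|_0+\|\Pi\|_0 .
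\end{equation}

\subsection{A priori bounds}

\begin{lemma}\label{apriori}
For each $M$ there is $T\in(0,1]$ such that every solution of class $k$ on an interval $[0,T']\subset[0,T]$, with data satisfying \eqref{data}, obeys \eqref{main1} on $[0,T']$.
\end{lemma}

\begin{proof}
Let $[0,T_1]\subset[0,T']$ be the largest interval on which
\begin{equation}\label{boot}
\|X(t)-X(0)\|_{k_0-1}+\|v(t)-v(0)\|_{k_0-1}\le\e_0 .
\end{equation}
Here $\e_0=\e_0(n)$ is so small that \eqref{boot} implies $|\nabla(X'-x)|\le1/2$. On this interval $\nabla X$, $(\nabla X)^{-1}$, $\nabla^2X$ and $\nabla v$ are bounded by $C(M)$. In particular $1+\eta/b\ge c(M)$.

The map $\Phi=(X',y)$ is a diffeomorphism of $D$. The traces of $(X_d-y)\circ\Phi^{-1}$ and $v\circ\Phi^{-1}$ on $\Sigma$ are $\eta$ and $(V,B)$. Using also $\nabla\psi=V+B\nabla\eta$ and the last identity in \eqref{bdry}, we get
\begin{equation}\label{KN}
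K_k(t)\le C(M,\cN_k(t)).
\end{equation}
Thus the constants in \eqref{pest} and \eqref{lin} depend only on $M$ and $\cN_{k_0}(t)$.

Let $|\alpha|=k$ and $Z=\Lambda_\e\p^\alpha$. We apply \eqref{lin} with $\xi=ZX$ and $\sigma=Z\pi$, which have the required regularity for $\e>0$. Let $f$ be $\pi$ or a component of $v$, and let $w=\nabla^Xf$. Applying $Z$ to $\p_lf=\p_lX\cdot w$, $1\le l\le d$, we find
\[
\p_l(Zf-ZX\cdot w)=\p_lX\cdot Zw-ZX\cdot\p_lw+R_l,
\]
where
\[
R_l=\Lambda_\e\sum_{0<\gamma<\alpha}\binom{\alpha}{\gamma}\p^\gamma\p_lX\cdot\p^{\alpha-\gamma}w+[\Lambda_\e,w]\cdot\p^\alpha\p_lX+[\Lambda_\e,\p_lX]\cdot\p^\alpha w .
\]
By Moser's estimate, \eqref{fried} and \eqref{pest},
\[
\|R_l\|_0\le C\big(\|\nabla w\|_{L^\infty}\|\nabla^2X\|_{k-2}+\|\nabla^2X\|_{L^\infty}\|\nabla w\|_{k-2}\big)\le C\cN_k .
\]
Hence $\|\nabla^X(Zf-ZX\cdot w)-Zw\|_0\le C\cN_k$, uniformly in $\e$. In view of \eqref{lag}, this means
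\[
\|\nabla^X\Pi+Z\p_tv\|_0+\|\dv^XU\|_0\le C\cN_k .
\]
Furthermore $\p_tU=Z\p_tv-Zv\cdot\nabla^Xv-ZX\cdot\p_t\nabla^Xv$, and $\|\Pi\|_0\le C\cN_k$ by \eqref{pest}. Therefore $\mathcal R\le C\cN_k$.

The function $\sqrt\fa\,N$ is Lipschitz. So, by \eqref{fried}, $e[ZX]$ converges to $e[\p^\alpha X]\in[0,\infty]$ at each time as $\e\to0$. At $t=0$ we have $Y=\id$ and $\sqrt\fa\,N\cdot\p^\alpha X=\sqrt{a_0}\,\p^\alpha\eta_0$, so the limit is finite. By \eqref{lin} and Gronwall's lemma, $e[ZX]$ is bounded uniformly in $\e$ and $t$. We may thus let $\e\to0$ in the integrated form of \eqref{lin}. Setting
\[
\cE_k=\|X-\id\|_k^2+\|v\|_{k-1}^2+\sum_{|\alpha|=k}e[\p^\alpha X],
\]
and using \eqref{lag} and \eqref{pest} for the first two terms, we obtain
\[
\cE_k(t)\le\cE_k(0)+\int_0^tC(M,\cN_{k_0})\,(\cE_k+\cN_k^2)\,dt'.
\]

The definition of $U$ gives $\|\p^\alpha v\|_0^2\le C(M)\cE_k$ for $|\alpha|=k$. We differentiate \eqref{normal} $k-1$ times and argue by induction on the number of vertical derivatives. The commutators are bounded by $C(M)(\|v\|_{k-1}+\|X-\id\|_k)$, so $\cN_k^2\le C(M)\cE_k$. Consequently
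\begin{equation}\label{gron}
\cE_k(t)\le\cE_k(0)+\int_0^tC(M,\cE_{k_0})\,\cE_k\,dt',\qquad t\in[0,T_1].
\end{equation}
Take first $k=k_0$. If $T=T(M)$ is small, \eqref{gron} gives $\cE_{k_0}\le C(M)$ on $[0,T_1]$. The left side of \eqref{boot} is then at most $C(M)t$, so $T_1=T'$ after a further reduction of $T$. For $k>k_0$ the inequality \eqref{gron} is now linear, and it gives $\cE_k\le C(M,M_k)$ on the same interval. By \eqref{KN} this bounds $K_k$.

It remains to bound the weighted part of $E_k$. If $\p^\alpha=\p_{j_1}\cdots\p_{j_k}$, the chain rule applied to $X_d=\eta\circ Y$ gives, in $H^{-1}(\R^n)$,
\[
\frac{N\cdot\p^\alpha X}{\det\nabla Y}=(\nabla^k\eta\circ Y)[\p_{j_1}Y,\dots,\p_{j_k}Y]+r_\alpha .
\]
The remainder $r_\alpha$ involves only derivatives of $\eta$ and $Y$ of order at most $k-1$, and it is bounded in $L^2$ by Moser's estimates. Multiplying by $\sqrt{a\circ Y}$ and by the Lipschitz entries of $(\nabla Y)^{-1}$, we conclude that $\|\sqrt a\,\nabla^k\eta\|_{L^2}\le C(M,M_k)$.
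\end{proof}

\subsection{Uniqueness and stability}
Consider two solutions on $[0,T]$ with $K_{k_0}\le K$ and gravities $g,\tilde g$. We use the same $\kappa$ for both initial charts. In this subsection $C=C(K,T)$, and a bar denotes a difference, $\bar f=f-\tilde f$.

We apply \eqref{lin}, for the first solution, with $\xi=\p_j\bar X$ and $\sigma=\p_j\bar\pi$. Let
\[
\cD=\|\bar X\|_1^2+\|\bar v\|_0^2+\sum_{j=1}^ne[\p_j\bar X]+\bar g^2 .
\]
From \eqref{normal} we have $|\p_y\bar v|\le C(|\nabla_x\bar v|+|\nabla\bar X|)$, so $\|\bar v\|_1^2\le C\cD$. Then \eqref{lag} and \eqref{e3} with $m=0$ give $\|\p_t\bar v\|_0^2+\|\p_j\bar\pi\|_0^2\le C\cD$.

With $f$ and $w$ as before, we differentiate $\p_l\bar f=\p_lX\cdot w-\p_l\tilde X\cdot\tilde w$ to get
\[
\p_l(\p_j\bar f-\xi\cdot w)-\p_lX\cdot\p_j\bar w=\p_l\p_j\tilde X\cdot\bar w+\p_l\bar X\cdot\p_j\tilde w-\xi\cdot\p_lw .
\]
The right side is bounded in $L^2$ by $C\cD^{1/2}$. For $f=\pi$ this uses $\bar w=-\p_t\bar v-\bar ge_d$ and $\nabla^2\tilde X\in L^2\cap L^\infty$. As in the proof of Lemma \ref{apriori}, it follows that $\mathcal R^2\le C\cD$. Hence $\cD'\le C\cD$.

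Initially $\bar X=(0,\cL\bar\eta_0)$ and $v=\nabla^X\cH_X\cL\psi_0$. Estimating $\cD(0)$ by \eqref{e3} with $m=1$, we arrive at
\begin{equation}\label{stab}
\sup_{[0,T]}\big(\|\bar X\|_1+\|\bar v\|_1\big)\le C\big(\|(\bar\eta_0,\bar\psi_0)\|_{H^{3/2}}+|\bar g|\big).
\end{equation}
By the trace theorem and \eqref{bdry}, the same bound holds for the $L^2(\R^n)$ norms of $Y-\tilde Y$, $\eta\circ Y-\tilde\eta\circ\tilde Y$ and $\psi\circ Y-\tilde\psi\circ\tilde Y$. Since $\tilde\eta$ and $\tilde\psi$ are Lipschitz, it also holds for $\|(\bar\eta,\bar\psi)\|_{L^2}$. This proves uniqueness in class $k_0$. Together with Lemmas \ref{dta} and \ref{apriori}, it also gives \eqref{main1}--\eqref{main3} once a solution of class $k$ is known to exist.

\subsection{Existence}
We shall pass to the limit by means of the following lemma.

\begin{lemma}\label{weak}
Let $(\eta_i,\psi_i)$ be solutions on $[0,T]$ with $\sup_{i,t}K_k<\infty$, gravities $g_i\to g$, and data converging to $(\eta_0,\psi_0)$ in distributions. Then a subsequence converges, locally uniformly on $[0,T]\times\R^n$, to a solution of class $k$ with gravity $g$ and data $(\eta_0,\psi_0)$.
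\end{lemma}

\begin{proof}
By \eqref{ww2} the time derivatives are bounded in $H^{k-3/2}$. So a subsequence converges locally uniformly, and weakly in $H^{k-1/2}$ for each $t$, to a pair $(\eta,\psi)$ which is Lipschitz in $t$ with values in $L^2$.

Fix $t$. The matrices $A$ of the charts $X_{\eta_i}$ converge locally uniformly. Testing with compactly supported $\varphi\in\cW$, we see that the only weak limit point of $\cH_{X_{\eta_i}}\cL\psi_i-\cL\psi_i$ in $\cW$ is $\cH_{X_\eta}\cL\psi-\cL\psi$. By \eqref{ubound}, $u_i\circ X_{\eta_i}\rightharpoonup u\circ X_\eta$ in $H^k(D)$. Hence $(V_i,B_i)\to(V,B)$ weakly in $H^{k-1/2}$ and locally uniformly. We conclude by dominated convergence in the integrated form of \eqref{ww2}.
\end{proof}

Assume first $g>0$. By \eqref{alow}, $E_k<\infty$ implies $\eta\in H^k$, and then $\psi\in H^k$ because $\nabla\psi=V+B\nabla\eta$. So Lemma \ref{abz} applies, with $s=k-1/2$, to every state with $E_k<\infty$.

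Let $T$ be as in Lemma \ref{apriori}, and let $T^*\in(0,T]$ be the supremum of the times $T'\le T$ up to which there is a solution of class $k$. On $[0,T^*)$ the solution satisfies \eqref{main1} and is Lipschitz in $t$ with values in $L^2$. It therefore extends to a solution of class $k$ on $[0,T^*]$, and $E_k(T^*)<\infty$ by Lemma \ref{apriori}. If $T^*<T$, Lemma \ref{abz} would continue it further. Thus $T^*=T$.

Now let $g=0$. We approximate by problems with gravity $\e$, taking care that the weighted norm stays bounded. Let
\[
\beta=\Lambda_1\Big(\sup_{|x'-\,\cdot\,|\le2}|\nabla\eta_0(x')|\Big),\qquad \eta_\e=\Lambda_\e\eta_0-\e\beta,\qquad \psi_\e(x)=\phi_0(x,\eta_\e(x)).
\]
The supremum is in $L^2$ by the local Sobolev inequality, so $\beta\in H^\infty$, with norms controlled by $M$. For $\e\le1$ we have $|\Lambda_\e\eta_0-\eta_0|\le\e\beta$, and hence $\eta_\e\le\eta_0$. Thus for small $\e$ the new domain $\Omega_\e$ is contained in $\Omega_0$, and the new velocity is the restriction of $u_0$. By \eqref{ubound} and the trace theorem, $K_k(\eta_\e,\psi_\e)\le C(M_k)$. Moreover $(\eta_\e,\psi_\e)\to(\eta_0,\psi_0)$ in $L^2$, and
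\[
\|\eta_\e-\eta_0\|_{C^2}\le C\e,\qquad \|\eta_\e\|_{H^k}\le C\e^{-1/2}.
\]

The difference $P_0-P_\e$ is bounded and harmonic in $\Omega_\e^*$. Its boundary value
\[
P_0(x,\eta_\e)=(\eta_\e-\eta_0)\int_0^1\p_yP_0\big(x,\eta_0+\tau(\eta_\e-\eta_0)\big)\,d\tau
\]
is $O(\e)$ in $C^2$. By the maximum principle and the boundary gradient estimate, $|\nabla(P_0-P_\e)|\le C\e$ on $\p\Omega_\e^*$. So the Taylor coefficient $a_\e$ of $(\eta_\e,\psi_\e)$, computed with gravity $\e$, satisfies $a_\e\le a_0+C\e$. For $|\alpha|=k$, \eqref{fried} with $f=\sqrt{a_0}$ now gives
\[
\|\sqrt{a_\e}\,\p^\alpha\eta_\e\|_{L^2}\le\|\sqrt{a_0}\,\Lambda_\e\p^\alpha\eta_0\|_{L^2}+C\e+C\e^{1/2}\|\eta_\e\|_{H^k}\le C(M_k).
\]
The same argument with $k=k_0$ shows that $E_{k_0}(\eta_\e,\psi_\e)\le C(M)$.

By the case of positive gravity, the corresponding solutions exist on an interval that depends only on $M$, with $K_k$ bounded uniformly in $\e$. Lemma \ref{weak} yields a solution of class $k$ for $g=0$. This completes the proof of Theorem \ref{main}. \qed

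\section{Proof of Theorem \ref{loss}}

We begin with small oscillating data. Let $\chi\ne0$ be a real Schwartz function whose Fourier transform is supported in the unit ball. For $\rho>0$ small and $\lambda\ge4$ put
\[
\psi_\lambda=\rho\,\lambda^{-k-1/2}\chi(x)\cos(\lambda x_1),\qquad\text{so that}\quad\|\psi_\lambda\|_{H^{k+1/2}}\le C\rho .
\]
Let $\eta_\lambda$, $X$, $v$ correspond to the data $(0,\psi_\lambda)$. Comparing with the zero solution in \eqref{stab} gives $\|X-\id\|_1+\|v\|_1\le C\lambda^{1-k}$. Since $\cN_k\le C$, interpolation yields
\[
\|X-\id\|_m+\|v\|_m\le C\lambda^{m-k},\qquad 1\le m\le k .
\]
Taking $m=k-2$ we get $\|v\|_{L^\infty}+\|\nabla\eta_\lambda\|_{L^\infty}\le C\lambda^{-2}$. By \eqref{lag} and \eqref{e1},
\[
\|\p_t^2X\|_1\le C\big\||v|^2\big\|_2\le C\|v\|_{L^\infty}\|v\|_2\le C\lambda^{-k}.
\]
On $\Sigma$ we have $X_d=\eta_\lambda\circ Y$, $X_d(0)=0$ and $\p_tX_d(0)=G(0)\psi_\lambda$. Also
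\[
\|\eta_\lambda-\eta_\lambda\circ Y\|_{L^2}\le\|\nabla\eta_\lambda\|_{L^\infty}\|Y-\id\|_{L^2}\le C\lambda^{-k}.
\]
Hence $\|\eta_\lambda(t)-t\,G(0)\psi_\lambda\|_{L^2}\le C\lambda^{-k}$. The operator $G(0)$ equals $|D_x|\tanh|D_x|$ if $b=1$, and $|D_x|$ if $b=\infty$. Restricting to frequencies larger than $\lambda/2$, we obtain
\begin{equation}\label{infl}
\|\eta_\lambda(t)\|_{H^r}\ge c\,\lambda^r\big(t\rho\,\lambda^{1/2-k}-C\lambda^{-k}\big).
\end{equation}

For each integer $m\ge1$, let $F_m$ be the set of $\psi_0\in\mathcal B$ such that $\|\eta(t)\|_{H^{k-1/2+1/m}}\le m$ for some $t\in[T/m,T]$. This set is invariant under translations. By Lemma \ref{weak}, uniqueness, and the weak lower semicontinuity of the norm, it is sequentially closed for the weak topology of $H^{k+1/2}$.

Suppose that $F_m$ has nonempty interior in $\mathcal B$. Then it contains a ball of $H^{k+1/2}$, with some center $\psi_*$. For a fixed small $\rho$ we have $\psi_*+\psi_\lambda(\cdot-x_0)\in F_m$ for all $\lambda\ge4$ and $x_0\in\R^n$. Translating, $\psi_*(\cdot+x_0)+\psi_\lambda\in F_m$. As $|x_0|\to\infty$ these functions converge weakly to $\psi_\lambda$. Thus $\psi_\lambda\in F_m$ for every $\lambda\ge4$, which contradicts \eqref{infl} as $\lambda\to\infty$.

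Each $F_m$ is therefore closed and nowhere dense. By Baire's theorem, $\mathcal B\setminus\bigcup_mF_m$ is a dense $G_\delta$ set, and its elements have the stated property. \qed

\begin{thebibliography}{99}

\bibitem{Ag} S. Agrawal, \emph{Uniform in gravity estimates for 2D water waves}, arXiv:2301.04599.

\bibitem{ABZ} T. Alazard, N. Burq and C. Zuily, \emph{On the Cauchy problem for gravity water waves}, Invent. Math. \textbf{198} (2014), 71--163.

\bibitem{Al} S. Alinhac, \emph{Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels}, Comm. Partial Differential Equations \textbf{14} (1989), 173--230.

\bibitem{CN} T. Cazenave and I. Naumkin, \emph{Local existence, global existence, and scattering for the nonlinear Schr\"odinger equation}, Commun. Contemp. Math. \textbf{19} (2017), 1650038.

\bibitem{CL} D. Christodoulou and H. Lindblad, \emph{On the motion of the free surface of a liquid}, Comm. Pure Appl. Math. \textbf{53} (2000), 1536--1602.

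\bibitem{CEG} D. C\'ordoba, A. Enciso and N. Grubic, \emph{Local wellposedness for the free boundary incompressible Euler equations with interfaces that exhibit cusps and corners of nonconstant angle}, Adv. Math. \textbf{433} (2023), 109299.

\bibitem{CSh} D. Coutand and S. Shkoller, \emph{Well-posedness of the free-surface incompressible Euler equations with or without surface tension}, J. Amer. Math. Soc. \textbf{20} (2007), 829--930.

\bibitem{CSu} W. Craig and C. Sulem, \emph{Numerical simulation of gravity waves}, J. Comput. Phys. \textbf{108} (1993), 73--83.

\bibitem{Eb} D. G. Ebin, \emph{The equations of motion of a perfect fluid with free boundary are not well posed}, Comm. Partial Differential Equations \textbf{12} (1987), 1175--1201.

\bibitem{GW} X. Gu and Y. Wang, \emph{On the construction of solutions to the free-surface incompressible ideal magnetohydrodynamic equations}, J. Math. Pures Appl. \textbf{128} (2019), 1--41.

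\bibitem{IPTT} M. Ifrim, B. Pineau, D. Tataru and M. A. Taylor, \emph{Sharp Hadamard local well-posedness, enhanced uniqueness and pointwise continuation criterion for the incompressible free boundary Euler equations}, arXiv:2309.05625.

\bibitem{KW} R. H. Kinsey and S. Wu, \emph{A priori estimates for two-dimensional water waves with angled crests}, Camb. J. Math. \textbf{6} (2018), 93--181.

\bibitem{KSZ} E. A. Kuznetsov, M. D. Spector and V. E. Zakharov, \emph{Formation of singularities on the free surface of an ideal fluid}, Phys. Rev. E \textbf{49} (1994), 1283--1290.

\bibitem{La} D. Lannes, \emph{Well-posedness of the water-waves equations}, J. Amer. Math. Soc. \textbf{18} (2005), 605--654.

\bibitem{Li} H. Lindblad, \emph{Well-posedness for the motion of an incompressible liquid with free surface boundary}, Ann. of Math. \textbf{162} (2005), 109--194.

\bibitem{Na} V. I. Nalimov, \emph{The Cauchy--Poisson problem}, Dinamika Splo\v{s}n. Sredy \textbf{18} (1974), 104--210.

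\bibitem{Wu1} S. Wu, \emph{Well-posedness in Sobolev spaces of the full water wave problem in 2-D}, Invent. Math. \textbf{130} (1997), 39--72.

\bibitem{Wu2} S. Wu, \emph{Well-posedness in Sobolev spaces of the full water wave problem in 3-D}, J. Amer. Math. Soc. \textbf{12} (1999), 445--495.

\bibitem{Wu3} S. Wu, \emph{Wellposedness of the 2D full water wave equation in a regime that allows for non-$C^1$ interfaces}, Invent. Math. \textbf{217} (2019), 241--375.

\bibitem{Za} V. E. Zakharov, \emph{Stability of periodic waves of finite amplitude on the surface of a deep fluid}, J. Appl. Mech. Tech. Phys. \textbf{9} (1968), 190--194.

\end{thebibliography}

\end{document}
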